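\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem*{hypV}{Hypothesis V}
\newcommand{\ep}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\GL}{\mathrm{GL}}

\begin{document}

\title{$\ell$-Torsion in Class Groups via Vojta's Height Inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $h_\ell(K)$ be the number of $\ell$-torsion ideal classes of a number
field $K$. We show that Vojta's height inequality, for rational points over
$\Q$ and with no boundary divisor, implies the conjectured bound
$h_\ell(K)\ll|\Delta_K|^\ep$ for every prime $\ell$ and every degree. More
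generally it implies that only $O(D^\ep)$ fields of a given degree have
discriminant $\pm D$, and hence gives the upper bound in the weak form of
Malle's conjecture for every group.
\end{abstract}

\section{Introduction}

Suppose that $K$ is a number field of degree $n$ and discriminant
$\Delta_K$, and that $\ell$ is a prime. We denote by $h_\ell(K)$ the number
of ideal classes of $K$ whose $\ell$-th power is trivial. Landau's estimate
for the class number gives $h_\ell(K)\ll_{n,\ep}|\Delta_K|^{1/2+\ep}$. The
truth is expected to be
\begin{equation}\label{conj}
h_\ell(K)\ll_{n,\ell,\ep}|\Delta_K|^{\ep}
\end{equation}
for every $\ep>0$; see Brumer and Silverman \cite{BS} and Duke \cite{Duke}.

The bound (\ref{conj}) is known when some form of genus theory is available
\cite{KW}. For the smallest primes there are other substantial savings. Thus
Bhargava, Shankar, Taniguchi, Thorne, Tsimerman and Zhao \cite{BSTTTZ} obtain
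the exponent $0.2784\ldots$ when $\ell=2$ and $n=3$ or $4$, and Chan and
Koymans \cite{CK} obtain $0.3193\ldots$ when $\ell=3$ and $n=2$. For general
$n$ and $\ell$ the benchmark has been the estimate
\begin{equation}\label{EVB}
h_\ell(K)\ll_{n,\ell,\ep}|\Delta_K|^{1/2-1/(2\ell(n-1))+\ep},
\end{equation}
which Ellenberg and Venkatesh \cite{EV} derived from the Generalized Riemann
Hypothesis. Heath-Brown \cite{HB} showed that much weaker assumptions on
Dirichlet $L$-functions give (\ref{EVB}) for quadratic and cubic fields. He
needed no assumption when the discriminant is smooth, or when the field is a
pure cubic, and Widmer \cite{Wid} has sharpened the latter case. Frei, Sofos
and Widmer \cite{FSW} have since shown that (\ref{EVB}) follows from
zero-free half-planes of the type given in \cite{QRH} and \cite{Liu}.

These arguments all rest on a supply of small ideals, and their exponents
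tend to $\tfrac12$ as $\ell$ grows. Shankar and Tsimerman \cite{ST} obtain
better exponents from further conjectures on $L$-functions, but only for
$\ell\le5$, and these too remain far from (\ref{conj}). In this paper we
replace the hypothesis on $L$-functions by a Diophantine one, and reach the
exponent $\ep$ in all cases.

\begin{hypV}
Let $X$ be a smooth, projective, geometrically irreducible variety over $\Q$,
with canonical divisor $K_X$. Let $A$ be a big divisor on $X$ and let
$\ep>0$. Then the logarithmic Weil heights attached to $K_X$ and $A$ satisfy
\[h_{K_X}(P)\le\ep h_A(P)+O(1)\]
for all $P\in X(\Q)$ outside some proper Zariski closed subset of $X$.
\end{hypV}

This is the special case of Vojta's Main Conjecture
\cite[Conjecture 3.4.3]{Vojta} in which the ground field is $\Q$ and the
boundary divisor is empty. It involves neither algebraic points nor
discriminants.

\begin{theorem}\label{T1}
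Assume Hypothesis V. Then for every degree $n$, every prime $\ell$ and every
$\ep>0$ we have
\[h_\ell(K)\ll_{n,\ell,\ep}|\Delta_K|^{\ep}\]
for all number fields $K$ of degree $n$.
\end{theorem}

We shall in fact establish Duke's discriminant multiplicity conjecture
\cite{Duke}, under the same hypothesis. Write $N_n(D)$ for the number of
isomorphism classes of fields of degree $n$ with $|\Delta_K|=D$.

\begin{theorem}\label{T2}
Assume Hypothesis V. Then $N_n(D)\ll_{n,\ep}D^\ep$ for every $n$ and every
$\ep>0$.
\end{theorem}

Theorem \ref{T1} follows from this by an observation of Duke. By class field
theory, $K$ has $(h_\ell(K)-1)/(\ell-1)$ everywhere unramified cyclic
extensions $L\subset\Qb$ of degree $\ell$. Each has degree $n\ell$ over $\Q$
and satisfies $|\Delta_L|=|\Delta_K|^\ell$. At most $n\ell$ of them lie in
any one isomorphism class, so that
\[h_\ell(K)\le1+n\ell(\ell-1)N_{n\ell}(|\Delta_K|^\ell).\]

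Theorem \ref{T2} also gives the upper bound conjectured by Malle
\cite{Malle}, with good uniformity in the ground field.

\begin{corollary}\label{C3}
Assume Hypothesis V. Let $n\ge2$, let $G\le S_n$ be transitive, and let $a$
be the least value of $n-\#\{\text{cycles of }\tau\}$ for $\tau\in G$ other
than the identity. Then a number field $k$ of degree $d$ has
\[O_{n,d,\ep}\big(|\Delta_k|^\ep B^{1/a+\ep}\big)\]
extensions of degree $n$ with Galois group $G$ and relative discriminant of
norm at most $B$.
\end{corollary}

Indeed a prime $p>n$ which divides the norm $\mathfrak N$ of the relative
discriminant divides it at least $a$ times. There are therefore
$O_n(B^{1/a})$ possible values of $\mathfrak N$, and for each we apply
Theorem \ref{T2} in degree $nd$, with $D=|\Delta_k|^n\mathfrak N$.
\bigskip

We should be clear about the status of these results. They are conditional,
and we have not been able to remove Hypothesis V. The recent preprint
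\cite{Torus} applies Vojta's inequality, for points of bounded degree, as a
theorem, which it cites as [OAI26, Theorem A]. We have not seen that source.
If it proves the inequality then everything in this paper is unconditional.

We should also mention that Kimura \cite[Remark 7.2]{Kimura} reports an
announcement by Alp\"oge of the bound (\ref{conj}), with a formal statement
in Lean. No written proof was available to Kimura, and we have not seen one.
That result would give the conclusion of Theorem \ref{T1} with no
hypothesis. By Kl\"uners and Wang \cite{KW} it would also give Theorem
\ref{T2} and Corollary \ref{C3} for solvable Galois groups. We know of no way
to deduce the non-solvable cases from it, nor Theorem \ref{T4} below.
\bigskip

Theorem \ref{T2} comes from a gap principle, which says that only boundedly
many fields of a given discriminant can have congruent reduced bases. To
state it we regard $\Qb$ as a subfield of $\mathbb C$. For each prime $p$ we
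fix an embedding of $\Qb$ in $\Qb_p$, with $|p|_p=p^{-1}$, and we write
$\|x\|_p$ for the largest $p$-adic absolute value of an entry of a matrix
$x$.

We make the following choices once for each isomorphism class of fields $K$
of degree $n$. Let $\sigma_1,\ldots,\sigma_n$ be the embeddings of $K$ in
$\Qb$. Map $K$ to $\R^n$ using the real embeddings, together with the real
and imaginary parts of one embedding from each complex conjugate pair. Choose
an integral basis $\omega_1,\ldots,\omega_n$ whose image $b_1,\ldots,b_n$ is
reduced in the sense of Lenstra, Lenstra and Lov\'asz \cite{LLL}. The
Gram--Schmidt vectors $b_j^*$ then satisfy
\begin{equation}\label{red}
b_j=b_j^*+\sum_{i<j}\mu_{ji}b_i^*,\qquad|\mu_{ji}|\le\tfrac12,\qquad
|b_j^*|^2\le2|b_{j+1}^*|^2.
\end{equation}
Let $\lambda_j=\lambda_j(K)$ be the power of $2$ for which
$\lambda_j\le|b_j^*|<2\lambda_j$. Since $|b_1|\ge1$ we have
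\begin{equation}\label{lam}
1\le\lambda_1\ll_n\lambda_2\ll_n\cdots\ll_n\lambda_n,\qquad
\lambda_1\cdots\lambda_n\le|\Delta_K|^{1/2}.
\end{equation}
Finally let $g_K$ be the matrix with entry $\sigma_a(\omega_j)$ in row $a$
and column $j$, so that $(\det g_K)^2=\Delta_K$.

\begin{theorem}\label{T4}
Assume Hypothesis V, and let $n\ge2$ and $\eta>0$. Let $D$ be a positive
integer, and let $q>n$ be a prime with $q\nmid D$ and $q\ge D^\eta$. Suppose
that $\mathcal A$ is a set of pairwise non-isomorphic fields of degree $n$,
all with $|\Delta_K|=D$, such that
\[\lambda_j(K)=\lambda_j(K')\quad(1\le j\le n)\qquad\text{and}\qquad
\|g_K-g_{K'}\|_q\le q^{-1}\]
for all $K,K'\in\mathcal A$. Then $\#\mathcal A\ll_{n,\eta}1$.
\end{theorem}

To deduce Theorem \ref{T2} we may suppose that $D$ is large. At most $1/\eta$
primes $q\ge D^\eta$ can divide $D$, so there is an admissible prime
$q\le2D^\eta$. Each entry of $g_K$ is an algebraic integer of degree at most
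$n$, and its reduction in $\overline{\mathbb F}_q$ takes one of at most
$nq^n$ values. Since $q$ is unramified in all the fields concerned, two
matrices with the same reduction satisfy $\|g_K-g_{K'}\|_q\le q^{-1}$. By
(\ref{lam}) there are $O_n(\log D)$ choices for each $\lambda_j$. Hence
\[N_n(D)\ll_{n,\eta}(nq^n)^{n^2}(\log D)^n\ll_{n,\eta}D^{n^3\eta}(\log D)^n,\]
and it suffices to take $\eta=\ep/(2n^3)$.
\bigskip

The idea behind Theorem \ref{T4} is as follows. The matrix $g_K$ defines a
rational point on the quotient of $\GL_n$ by row permutations. When one
estimates the height of this point with respect to the canonical divisor, the
ramified primes make up for what is lost at infinity, because the basis is
reduced. This remains true on every subvariety. We now take $m$ fields from
$\mathcal A$ at once. They share their ramified primes, so the error in this
balance is a power of $D$ independent of $m$. The congruence at $q$, on the
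other hand, gains about $q^m$. For large $m$ this contradicts Hypothesis V.

Several ingredients have precedents. The closest is McKinnon's proof
\cite{McK} that Vojta's conjecture makes rational points on K3 surfaces repel
each other, and so bounds their number. Silverman \cite{Sil} applied the
conjecture on blow-ups to control congruences, and Vojta \cite{Vabc} used
rational points on varieties of large dimension to deduce the $abc$
conjecture from it. Sorting points modulo an auxiliary prime is the first
step of the determinant method \cite{HBdet}. The analogy between counting
fields and counting rational points is developed by Ellenberg, Satriano and
Zureick-Brown \cite{ESZ}.

\section{Jacobians --- A Consequence of Hypothesis V}

We begin by recasting Hypothesis V as an inequality for Jacobian
determinants. For $P=(y_1,\ldots,y_M)\in\Q^M$ and a place $v$ of $\Q$ we set
\[H_v(P)=\max(1,|y_1|_v,\ldots,|y_M|_v),\qquad H(P)=\prod_vH_v(P).\]

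\begin{lemma}\label{key}
Assume Hypothesis V. Let $Y\subseteq\A^M$ be a closed, geometrically
irreducible subvariety over $\Q$, of dimension $J\ge1$. Let $Z\to Y$ be a
finite \'etale cover, and let $\mathcal F$ be a finite set of regular
functions on $Z$, defined over $\Qb$. Then there are a constant $C$, and a
non-empty open subset $Y_0$ of the smooth locus of $Y$, for which the
following holds.

Let $P\in Y_0(\Q)$ and let $Q\in Z(\Qb)$ lie over $P$. Let $t_1,\ldots,t_J$
be a basis of the $\Q$-vector space $T_PY$, regarded also as tangent vectors
at $Q$. For each place $v$ of $\Q$ choose functions
$f_{v,1},\ldots,f_{v,J}\in\mathcal F$ and positive real numbers
$R_{v,i}\ge|f_{v,i}(Q)|_v$. Put
\[G_v=\frac{|\det(df_{v,i}(t_j))_{i,j}|_v}{R_{v,1}\cdots R_{v,J}},\qquad
L_v=\prod_R\max(R,R^{-1}),\]
where $R$ runs over the \emph{distinct} values among
$R_{v,1},\ldots,R_{v,J}$. If $G_v=L_v=1$ for all but finitely many $v$, then
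\[\prod_vG_v\le C\,H(P)^2\prod_vL_v.\]
\end{lemma}

We call $R_{v,i}$ the \emph{radius} assigned to $f_{v,i}$. It is essential
that $L_v$ counts each radius only once, however many functions share it.
\medskip

For the proof we may treat each irreducible component $Z'$ of $Z$ over $\Qb$
separately, and assume that $Q\in Z'$. Functions which vanish identically on
$Z'$ make the determinant zero, and we discard them. Let $\mathcal U$ be the
finite set of rational functions on $Z'$ of the form $f$, $1/f$ or $f/f'$,
with $f,f'\in\mathcal F$.

Our first task is to choose a model of $Y$. Each $u\in\mathcal U$ satisfies a
non-trivial equation $a_0u^d+\cdots+a_d=0$ with coefficients in $\Q(Y)$. Let
$\overline Y$ be the closure of $Y$ in $\PP^M$. By resolution of
singularities there are a smooth projective variety $X$ over $\Q$ and a
birational morphism $X\to\overline Y$, such that all the maps
$(a_0:\cdots:a_d)$ are morphisms on $X$. Let $E$ be the pull-back to $X$ of
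the hyperplane at infinity. This divisor is effective and big.

Let $\phi:X'\to X_{\Qb}$ be the normalization of $X_{\Qb}$ in the function
field of $Z'$. Then $\phi$ is finite. It is \'etale outside $E$, since there
$X'$ is a component of $(X\setminus E)\times_YZ$. Moreover each
$u\in\mathcal U$ is a morphism from $X'$ to $\PP^1$. To see this, note that
the closure of the graph of $u$ lies in the zero locus of the binary form
with coefficients $(a_0:\cdots:a_d)$. It is therefore finite and birational
over the normal variety $X'$, and so is isomorphic to $X'$.

We choose $Y_0$ so that $X\to\overline Y$ is an isomorphism over $Y_0$, and
so that no $f\in\mathcal F$ vanishes at a point of $Z'$ over $Y_0$. We also
remove from $Y_0$ the exceptional set in Hypothesis V for $A=E$ and $\ep=1$.
Fix an adelic metric $(\|\cdot\|_v)_v$ on $\det T_X$, as in
\cite[\S2.7]{BG}, and put $t=t_1\wedge\cdots\wedge t_J$. The sum
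$-\sum_v\log\|t\|_v$ is a Weil height of $P$ for the divisor $-K_X$. Thus
Hypothesis V gives
\begin{equation}\label{voj}
\prod_v\|t\|_v\ll H(P).
\end{equation}

Next take any $u_1,\ldots,u_J\in\mathcal U$, and let
$\mathbf u:X'\to(\PP^1)^J$ be the resulting morphism. Pulling back $J$-forms
defines a rational section of the line bundle
\[\mathrm{Hom}\big(\mathbf u^*\mathcal O(K_{(\PP^1)^J}),\,
\phi^*\mathcal O(K_X+E)\big).\]
We claim that this section is regular. Since $X'$ is normal it is enough to
check this at the generic point of each prime divisor $F$ of $X'$. There the
pull-back of a regular $J$-form is a regular section of
$K_{X'}=\phi^*K_X+(e-1)F$, where $e$ is the ramification index of $F$. If
$e>1$ then $\phi(F)$ lies in $E$, so that $\phi^*E\ge eF$. This proves the
claim.

A regular section of an adelically metrized line bundle on a projective
variety has $v$-adic norm at most some constant $C_v$, with $C_v=1$ for
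almost all $v$. We use the metrics $\|du\|_v=\max(1,|u|_v)^2$ on
$K_{\PP^1}$, and $\|1\|_v=H_v^{-1}$ on $\mathcal O(E)$. It follows that
\begin{equation}\label{jac}
|(du_1\wedge\cdots\wedge du_J)(t)|_v\le C_vH_v(P)\|t\|_v
\quad\text{whenever}\quad\max_i|u_i(Q)|_v\le1.
\end{equation}
As $\mathcal U$ is finite we may use the same constants $C_v$ for every
choice of $u_1,\ldots,u_J$.

Now fix $v$, and group the functions $f_{v,i}$ according to their radii. Let
$f_1,\ldots,f_c$ be the group with radius $R$, numbered so that $f_1$ has the
largest $v$-adic absolute value at $Q$. Put $u_i=f_i/f_1$ for $2\le i\le c$.
Then
\begin{align*}
df_1\wedge\cdots\wedge df_c
&=f_1^{c-1}\,df_1\wedge du_2\wedge\cdots\wedge du_c\\
&=-f_1^{c+1}\,d(1/f_1)\wedge du_2\wedge\cdots\wedge du_c.
\end{align*}
If $|f_1(Q)|_v\le1$ we use the first expression, with $u_1=f_1$. Otherwise we
use the second, with $u_1=1/f_1$. In either case $|u_i(Q)|_v\le1$ for every
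$i$, and the scalar factor has absolute value at most $R^c\max(R,R^{-1})$. We
multiply over all the groups and apply (\ref{jac}), to find that
\[G_v\le C_vH_v(P)\|t\|_vL_v.\]
The lemma follows on taking the product over $v$ and using (\ref{voj}).

\section{Reduced Bases --- Local Estimates}

The results of this section are unconditional, and the implied constants
depend only on $n$. At each place we describe polynomials in the entries of
an $n\times n$ matrix $x$, together with suitable radii at $x=g_K$. Given
such a polynomial $f$, and a matrix $\xi$, we write
\[df(\xi)=\frac{d}{ds}f(g_K+s\,g_K\xi)\Big|_{s=0}.\]
Let $\mathcal O_p$ be the valuation ring of $\Qb_p$.

\begin{lemma}\label{fin}
There is a finite set $\mathcal S\subset\GL_n(\Qb)$, depending only on $n$,
such that for every $K$ and every prime $p>n$ one can write
\[g_K=\Phi\,\mathrm{diag}(\rho_1,\ldots,\rho_n)\,k\]
with $\Phi\in\mathcal S$, $k\in\GL_n(\mathcal O_p)$ and
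$|\rho_a|_p=p^{-\alpha_a}$. Here the $\alpha_a$ are rational numbers in
$[0,1)$ with denominators at most $n$, and they all vanish if
$p\nmid\Delta_K$.
\end{lemma}

Let $\Lambda$ be the ring of integers of the maximal unramified extension of
$\Q_p$. Since $p>n$ any ramification at $p$ is tame, so that
\[\mathcal O_K\otimes_{\Z}\Lambda\cong\prod_s\Lambda[p^{1/e_s}],\qquad
\sum_se_s=n.\]
All the $e_s$ equal $1$ if $p\nmid\Delta_K$. This algebra has a
$\Lambda$-basis consisting of the elements $p^{j/e_s}$, for $0\le j<e_s$, in
the various factors. Its $\Lambda$-algebra homomorphisms to $\Qb_p$ are
induced by the $\sigma_a$. Up to a permutation of the rows, their matrix with
respect to this basis is block diagonal, with blocks
\[\big(\zeta^{ij}p^{j/e}\big)_{0\le i,j<e}
=\big(\zeta^{ij}\big)_{0\le i,j<e}\,
\mathrm{diag}(1,p^{1/e},\ldots,p^{(e-1)/e}).\]
Here $e=e_s$, and $\zeta$ is a primitive $e$-th root of unity. Passing to the
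basis $\omega_1,\ldots,\omega_n$ multiplies this matrix on the right by an
element of $\GL_n(\Lambda)$, and the lemma follows.
\medskip

At a prime $p>n$ we shall use the $n^2$ functions
\begin{equation}\label{fp}
(\Phi^{-1}x)_{aj},\quad\text{with radius }|\rho_a|_p.
\end{equation}
Such a function takes the value $\rho_ak_{aj}$ at $g_K$, so the radius is
admissible. Its differential is $\xi\mapsto\rho_a(k\xi)_{aj}$.

We turn to the infinite place. The real matrix with columns $b_1,\ldots,b_n$
equals $\Psi g_K$, where $\Psi$ belongs to a finite subset of $\GL_n(\Qb)$
depending only on $n$. We shall use the functions
\begin{equation}\label{finf}
\begin{array}{lll}
F_{aj}(x)=(\Psi x)_{aj},&\text{with radius }c_1\lambda_j
&(1\le a,j\le n),\\[3pt]
F'_{ij}(x)=\big((\Psi x)^T\Psi x\big)_{ij},&\text{with radius }c_1\lambda_i^2
&(1\le i<j\le n).
\end{array}
\end{equation}
By (\ref{red}) and (\ref{lam}) we have $|b_j|\ll\lambda_j$, and for $i<j$ we
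have
\[|b_i\cdot b_j|\le\sum_{h\le i}|b_h^*|^2\ll\lambda_i^2.\]
We may therefore choose $c_1=c_1(n)$ so that all these radii are admissible,
and at least $1$. The differentials of the functions (\ref{finf}) are real
when $\xi$ is real.

\begin{lemma}\label{inf}
There is a constant $\kappa=\kappa(n)>0$ such that, for every non-zero
$\xi\in M_n(\Z)$, one of the functions $f$ in (\ref{finf}), with radius $R$
say, satisfies $|df(\xi)|\ge\kappa R$.
\end{lemma}

To prove this we put $w_j=\sum_i\xi_{ij}b_i$. Then $dF_{aj}(\xi)$ is the
$a$-th coordinate of $w_j$, and
\[dF'_{ij}(\xi)=w_i\cdot b_j+b_i\cdot w_j.\]
Let $j$ be the least index with $w_j\ne0$, and let $h$ be the largest index
with $\xi_{hj}\ne0$. Since $\xi_{hj}$ is an integer we have
\[|b_h^*\cdot w_j|=|\xi_{hj}|\,|b_h^*|^2\ge|b_h^*|^2.\]
If $h\ge j$ this gives $|w_j|\ge|b_h^*|\gg\lambda_j$, and one of the
functions $F_{aj}$ will do. Suppose then that $h<j$. By (\ref{red}) the
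vector $b_h^*$ is a linear combination of $b_1,\ldots,b_h$ with coefficients
$O(1)$. Hence there is an index $i\le h$ for which
\[|b_i\cdot w_j|\gg\lambda_h^2\gg\lambda_i^2.\]
Since $i<j$ we have $w_i=0$, so that $|dF'_{ij}(\xi)|\gg\lambda_i^2$. This
proves the lemma.

\section{The Gap Principle --- Proof of Theorem \ref{T4}}

The group $S_n$ acts freely on $\GL_n$ by permuting the rows. Let
$\pi:\GL_n\to W$ be the quotient map. Then $W$ is a smooth affine variety
over $\Q$, and $\pi$ is finite and \'etale. The coordinate ring of $W$ is
generated by $(\det x)^{-2}$ together with finitely many invariant
polynomials in $\Z[x]$. We use these generators to embed $W$ as a closed
subvariety of an affine space.

The Galois group of $\Qb/\Q$ permutes the rows of $g_K$, so that
$P_K=\pi(g_K)$ is a rational point of $W$. This point determines $K$, since
any row of $g_K$ generates a field isomorphic to $K$. One coordinate of $P_K$
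is $1/\Delta_K$ and the others are integers. By (\ref{red}) and (\ref{lam})
the entries of $g_K$ are $O_n(|\Delta_K|^{1/2})$. There is therefore a
constant $c_2=c_2(n)$ such that
\begin{equation}\label{ht}
H(P_{K_1},\ldots,P_{K_m})\ll_nD^{c_2}
\end{equation}
whenever $K_1,\ldots,K_m$ all have discriminant $\pm D$. The exponent does
not depend on $m$, because $D$ is a common denominator for all the
coordinates.

The map $\xi\mapsto d\pi(g_K\xi)$ is an isomorphism from $M_n(\Qb)$ to the
tangent space of $W$ at $P_K$, taken over $\Qb$. It is unchanged when the
rows of $g_K$ are permuted, and hence commutes with the Galois action. We use
it to identify $T_{P_K}W$ with $M_n(\Q)$. This agrees with the notation
$df(\xi)$ of the previous section.
\bigskip

We now fix an integer $m$ so large that
\begin{equation}\label{mch}
\eta(m-n^2-1)>2c_2+n^2+2,
\end{equation}
and suppose that the theorem is false. There is then a sequence of sets
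$\mathcal A_\nu$ satisfying its hypotheses, each with its own $D$ and $q$,
such that $\#\mathcal A_\nu\to\infty$. Put
\[\Sigma=\bigcup_\nu\big\{(P_{K_1},\ldots,P_{K_m}):
K_1,\ldots,K_m\in\mathcal A_\nu\big\}\subseteq W^m(\Q).\]
The points $P_K$ are distinct. Thus there is a coordinate $y$ on $W$ for
which the sets $S_\nu=\{y(P_K):K\in\mathcal A_\nu\}$ have unbounded size. A
non-zero polynomial in $m$ variables cannot vanish on $S_\nu^m$ once
$\#S_\nu$ exceeds its degree. It follows that $\Sigma$ projects onto a
Zariski dense subset of $\A^m$.

The Zariski closure of $\Sigma$ over $\Qb$ therefore has an irreducible
component $Y$ of dimension $J\ge m$. The set $\Sigma\cap Y$ is dense in $Y$
and consists of rational points, so $Y$ is defined over $\Q$.

We apply Lemma \ref{key} to $Y$, taking $Z$ to be its inverse image in
$\GL_n^m$. Write $(x^{(1)},\ldots,x^{(m)})$ for a point of $\GL_n^m$. We let
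$\mathcal F$ consist of the entries of the matrices $x^{(r)}$ and
$x^{(r)}-x^{(1)}$, together with the functions (\ref{fp}) and (\ref{finf}) of
each $x^{(r)}$, for all possible $\Phi$ and $\Psi$. This is a finite set. The
lemma provides an open set $Y_0$, and $\Sigma\cap Y_0$ is infinite. Only
finitely many fields have bounded discriminant, so there are points
\[P=(P_{K_1},\ldots,P_{K_m})\in\Sigma\cap Y_0\]
for which $D$ is arbitrarily large. From now on implied constants may depend
on $n$, $m$ and $Y$, but not on $P$.

Take such a point, and put $Q=(g_1,\ldots,g_m)$, where $g_r=g_{K_r}$. The
tangent space $T_PY$ is a subspace of $M_n(\Q)^m$. We choose
$t_1,\ldots,t_J$ to be a $\Z$-basis of the lattice
\[\Gamma=T_PY\cap M_n(\Z)^m.\]
This lattice is primitive, so the $t_j$ remain linearly independent modulo
every prime. That has the following consequence. Suppose we have $mn^2$
linear forms in $(\xi_1,\ldots,\xi_m)\in M_n(\Q)^m$ whose coefficient matrix
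lies in $\GL_{mn^2}(\mathcal O_p)$. Then $J$ of these forms, say
$l_1,\ldots,l_J$, satisfy
\begin{equation}\label{unit}
|\det(l_i(t_j))|_p=1.
\end{equation}
We proceed to select the functions $f_{v,i}$, distinguishing four types of
place.
\medskip

\emph{Primes $p>n$ other than $q$.} We start from the functions (\ref{fp}) on
each of the $m$ factors. After division by the corresponding numbers
$\rho_a$, their differentials are the entries of matrices $k_r\xi_r$ with
$k_r\in\GL_n(\mathcal O_p)$. By (\ref{unit}) we may select $J$ of them so
that $G_p=1$. If $p\nmid D$ then every radius is $1$, and $L_p=1$. If
$p\mid D$ then Lemma \ref{fin} allows at most $n^2$ distinct radii, all lying
in $(p^{-1},1]$, so that $L_p\le p^{n^2}$. For these primes together we thus
have
\begin{equation}\label{e1}
\prod_pG_p=1,\qquad\prod_pL_p\le D^{n^2}.
\end{equation}

\emph{Primes $p\le n$.} We use the entries of the $x^{(r)}$, with radius $1$.
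Their differentials are the entries of the matrices $g_r\xi_r$. The exponent
of $p$ in $D$ is bounded in terms of $n$, whence $\|g_r^{-1}\|_p\ll1$. Thus
the entries of the $\xi_r$ are linear combinations of these differentials,
with bounded coefficients. On applying (\ref{unit}) to the entries of the
$\xi_r$, and expanding the determinant, we obtain a selection with
\begin{equation}\label{e2}
G_p\gg1,\qquad L_p=1.
\end{equation}

\emph{The prime $q$.} We use the entries of $x^{(1)}$ with radius $1$, and
the entries of $x^{(r)}-x^{(1)}$, for $r\ge2$, with radius $q^{-1}$. These
radii are admissible by the hypothesis of the theorem. The differentials are
the entries of $g_1\xi_1$ and of $g_r\xi_r-g_1\xi_1$. Since $q\nmid D$, each
$g_r$ lies in $\GL_n(\mathcal O_q)$, and so (\ref{unit}) applies. At most
$n^2$ of the $J$ selected functions have radius $1$. Hence
\begin{equation}\label{e3}
G_q\ge q^{J-n^2},\qquad L_q\le q.
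\end{equation}

\emph{The infinite place.} We start from the functions (\ref{finf}) on each
of the $m$ factors, and divide each differential by its radius. This produces
a finite set of real linear forms on $\Gamma\otimes\R$. By Lemma \ref{inf},
at each non-zero point of $\Gamma$ one of these forms has modulus at least
$\kappa$. The forms must span the dual space, since otherwise the region in
which they all have modulus less than $\kappa$ would have infinite volume,
contrary to Minkowski's theorem.

Choose $l_1,\ldots,l_J$ among them so that $G_\infty=|\det(l_i(t_j))|$ is
maximal. By Cramer's rule every other form is a combination of
$l_1,\ldots,l_J$ with coefficients of modulus at most $1$. Minkowski's linear
forms theorem supplies a non-zero point of $\Gamma$ at which
$|l_i|\le G_\infty^{1/J}$ for every $i$. We deduce that
$\kappa\le JG_\infty^{1/J}$. Moreover all $m$ fields have the same values
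$\lambda_j$, so the only radii which occur are $c_1\lambda_j$ and
$c_1\lambda_j^2$. In view of (\ref{lam}) we conclude that
\begin{equation}\label{e4}
G_\infty\gg1,\qquad L_\infty\ll(\lambda_1\cdots\lambda_n)^3\le D^{3/2}.
\end{equation}
\medskip

It remains to insert (\ref{ht}) and (\ref{e1})--(\ref{e4}) into Lemma
\ref{key}. This yields
\[q^{J-n^2}\ll q\,D^{2c_2+n^2+3/2}.\]
Since $J\ge m$ and $q\ge D^\eta$ we obtain
\[D^{\eta(m-n^2-1)}\ll D^{2c_2+n^2+3/2}\]
for arbitrarily large $D$. This contradicts (\ref{mch}), and Theorem \ref{T4}
follows.
\bigskip

Hypothesis V entered only through (\ref{voj}), and we have used much less
than its full strength. The argument would still succeed if the factor
$H(P)^2$ in Lemma \ref{key} were replaced by $H(P)^{\psi(J)}$, for any fixed
function $\psi$ with $\psi(J)=o(J)$, and if the lemma were known only for the
subvarieties of $W^m$ and the functions used above.

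\end{document}
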